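\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\allowdisplaybreaks

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\ER}{E_R^{\infty}}

\title[Entanglement and the Transpose]{On the Regularized Relative
Entropy of\\[5pt] Entanglement of a State and its Transpose}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

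\begin{abstract}
We show that the regularized relative entropy of entanglement is not
additive. There are finite dimensional states $\rho$, with positive
partial transpose, for which it is arbitrarily large and increases by
an arbitrarily small amount when $\rho$ is tensored with its
transpose. We then deduce that a local measurement can almost double
this quantity, and that the regularized geometric measure is not
additive either.
\end{abstract}

\maketitle

\section{Introduction}

Consider a state $\rho$ on a tensor product $A\otimes B$ of finite
dimensional Hilbert spaces. Its relative entropy of entanglement
\cite{vprk} and the regularization of this quantity are
\[
E_R(\rho)=\min_{\sigma\ \mathrm{separable}}D(\rho\|\sigma),
\qquad
\ER(\rho)=\lim_{n\to\infty}\frac1nE_R(\rho^{\otimes n}),
\]
where $D(\rho\|\sigma)=\Tr\,\rho(\log\rho-\log\sigma)$. By the
generalized quantum Stein's lemma \cite{bp,hy,l}, $\ER$ is the optimal
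error exponent for testing $\rho$ against separable states, and it
determines the conversion rates under asymptotically non-entangling
operations. By construction $\ER(\rho\otimes\rho)=2\ER(\rho)$. It is a
long-standing question, see \cite{bhpv}, whether
\begin{equation}\label{eq:add}
\ER(\rho\otimes\rho')=\ER(\rho)+\ER(\rho')
\end{equation}
holds for two different states. We prove that it fails, and by the
largest possible margin: the left side can be arbitrarily close to
each of the two terms on the right, while these are arbitrarily large.

Vollbrecht and Werner \cite{vw} showed that $E_R$ itself is not
additive, using two copies of one state. Many later counterexamples to
additivity pair an object with its complex conjugate, following Hayden
and Winter \cite{hw}; see \cite{zch} for multipartite entanglement
measures and \cite{w} for recent unbounded gaps in the Holevo
information. To use this pairing against \eqref{eq:add} one needs a
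lower bound for all tensor powers of $\rho$. Bounds of this kind were
obtained from partial transposes in \cite{csw,mo,fn}. However, the
operator norms used in \cite{mo,fn} are multiplicative on all pairs and
do not change under conjugation, so they apply equally well to the
paired object. Collins and Youn \cite{cy} found a violation for the
regularized minimum output entropy, but in the infinite dimensional
commuting operator setting.

\begin{notation}
We write $\Tr$ for the trace, $\tr$ for the normalized trace and
$S(\rho)$ for the von Neumann entropy. Logarithms are natural. For a
matrix $H$ on $A\otimes B$, its transpose is $H^T$ and its right
partial transpose is $H^\Gamma=(\mathit{id}\otimes T)(H)$. In a tensor
product of bipartite systems, the words \textit{product} and
\textit{separable} refer to the cut between all the $A$ factors and all
the $B$ factors. In particular a product vector $a\otimes b$ in
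$A^{\otimes m}\otimes B^{\otimes m}$ may be entangled across the $m$
copies.
\end{notation}

Our construction resembles a decomposition of Mingo, Popa and Szpojankowski
\cite{mps}. They cut the partial transpose of a Haar unitary into
pieces, each the product of a block diagonal matrix and a permutation,
and show that the pieces are asymptotically free. The limit is
distributed like a normalized sum of free Haar unitaries. They also
show that such a matrix is asymptotically free from its own transpose.
We assemble a self-adjoint
matrix $H$ from asymptotically free pieces, each built on the product
of a permutation and a diagonal matrix. Freeness keeps $H$ and
$H^\Gamma$ bounded. We then need $H$ to differ from $H^T$ in a sense
which is uniform in the tensor power: $H\otimes H^T$ has a large
expectation in a product vector, whereas $H^{\otimes m}$ has an
exponentially small one in every product vector. This does not follow
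from the moment computations of \cite{mps}, and we prove it by additive
combinatorics. The idea of passing a square root barrier in this way
goes back to Bourgain \cite{bo}.

In Section 2 we construct $H$; its properties are collected in Theorem
\ref{thm:H}. The one deep ingredient is the polynomial Freiman--Ruzsa
theorem of Gowers, Green, Manners and Tao \cite{ggmt}. In Section 3 we
prove an upper bound on $\ER(\rho\otimes\rho^T)$ which holds for every
state, and we apply it to the state proportional to $1+H$. The main
result is Theorem \ref{thm:main}. The dimensions involved are very
large and we do not estimate them.

\section{Cancellation results for tensor powers\\[2pt]
on product vectors}

\subsection{A permutation with phases}

Throughout this section $p>1024$ is a prime and $\bF$ is the field with
$p$ elements. For $z=(u,v)\in\bF^2$ let
\[
\ell_1z=u,\qquad \ell_2z=v,\qquad \ell_3z=2u+v,\qquad \ell_4z=-3u-2v.
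\]
Any two of these forms are linearly independent. The map
$\iota z=(\ell_3z,\ell_4z)$ is a linear involution of $\bF^2$ which is
not a scalar. Let $e_i\in\bF^2$ span the kernel of $\ell_i$ for
$i\le4$, and put $e_i=e_1$ for $i>4$.

\begin{definition}\label{def:U}
Fix $g:\bF^2\to\mathbb R$ with $g(\iota z)=-g(z)$, such that $\pi$ and
the values of $g$ at representatives of the two-point orbits of $\iota$
are linearly independent over $\mathbb Q$. Define a matrix $U$ on
$\ell^2(\bF^2)=\bC^p\otimes\bC^p$ by
\[
U\delta_z=e^{ig(z)}\,\delta_{\iota z}.
\]
\end{definition}

The matrix $U$ is a self-adjoint unitary. The non-zero entries of
$U^\Gamma$ lie in row $(\ell_3z,\ell_2z)$ and column
$(\ell_1z,\ell_4z)$. Both are bijective functions of $z$, so $U^\Gamma$
is a self-adjoint unitary as well.

For a finite set $G$ and $z\in(\bF^2)^G$ put
$\Omega_G(z)=\exp\big(i\sum_{t\in G}g(z_t)\big)$. If $|G|=N$, the
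matrix elements of $U^{\otimes N}$ between product vectors are given by
\begin{equation}\label{eq:form}
\Lambda(f_1,f_2,f_3,f_4)
=\sum_{z\in(\bF^2)^G}\Omega_G(z)\prod_{i=1}^4f_i(\ell_iz),
\qquad f_i\in\ell^2(\bF^G),
\end{equation}
where the forms $\ell_i$ act coordinatewise. Constants in this section
may depend on $p$ and $g$, but never on $N$.

\subsection{Box norms along a subspace}

Let $\cG_1,\dots,\cG_r$ be subgroups of a finite abelian group $\cG$,
and write $\Delta_hf(z)=f(z+h)\overline{f(z)}$. The box norm of
$f:\cG\to\bC$ is defined by
\[
\|f\|_\Box^{2^r}=\bE_{z\in\cG}\,\bE_{h_1\in\cG_1,\dots,h_r\in\cG_r}\,
\Delta_{h_1}\cdots\Delta_{h_r}f(z).
\]
We recall its standard properties, which follow from
\cite[Appendix B]{gt} applied to the functions
$(h_1,\dots,h_r)\mapsto f(z+h_1+\dots+h_r)$.
\begin{enumerate}
\item[(b1)] If the $2^r$ occurrences of $f$ in this average are
replaced by different functions, the modulus of the average is at most
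the product of their box norms.
\item[(b2)] If $|f_j|\le1$ and $f_j$ is invariant under $\cG_j$ for
each $j$, then $|\bE\,ff_1\cdots f_r|\le\|f\|_\Box$.
\item[(b3)] The box norm satisfies the triangle inequality and is
multiplicative over direct products. For $r\ge2$ it does not change
when $f$ is multiplied by a character.
\end{enumerate}

\begin{notation}
Let $X\subseteq\bF^G$ be a subspace. Then $X^2$ is a subgroup of
$(\bF^2)^G$, and it contains the subgroups
$Xe_j=\{(h_te_j)_{t\in G}:h\in X\}$. For $r\ge4$ we let $\beta_r(X)$ be
the maximum, over $z_0\in(\bF^2)^G$, of the box norm of
$z\mapsto\Omega_G(z_0+z)$ on $X^2$ with respect to
$Xe_1,\dots,Xe_r$. Thus $\beta_r(X)\le1$. Coordinates on which $X$
vanishes can be deleted without changing $\beta_r(X)$.

For $S,J\subseteq G$ we let $X|_S$ be the projection of $X$ to $\bF^S$,
and we put
\[
X_J=\{x\in X:x|_J=0\},\qquad \rk(S|J)=\dim (X_J|_S),\qquad
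\rk(S)=\rk(S|\emptyset).
\]
Then $\rk(S|J)=\rk(S\cup J)-\rk(J)$, and this is non-increasing in $J$.
\end{notation}

\begin{lemma}\label{lemma:rules}${}$
\begin{enumerate}
\item[$(i)$] If $Y\subseteq X$ is a subspace, then
$\beta_r(X)\le\beta_r(Y)$.
\item[$(ii)$] If $G$ is the disjoint union of $I,S_1,\dots,S_l$ and
$\rk(I|S_j)=\rk(I)$ for each $j$, then
$\beta_r(X)\le\beta_{r+l}(X|_I)$.
\item[$(iii)$] There is $\kappa_r<1$ such that $\beta_r(X)\le\kappa_r$
whenever $1\le|G|\le32$ and $X$ is spanned by one vector with no zero
entry.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ In the average defining the box norm, fix the coset of $z$ modulo
$Y^2$ and the coset of each $h_j$ modulo $Ye_j$. The remaining average
involves $2^r$ translates of $\Omega_G$. By (b1) its modulus is at most
$\beta_r(Y)^{2^r}$.

$(ii)$ Fix $z_0$ and $h_1,\dots,h_r$, and for $S\subseteq G$ let
$\Psi_S(z)=\Delta_{h_1}\cdots\Delta_{h_r}\Omega_S(z_0+z)$. Then
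$\Psi_G=\Psi_I\Psi_{S_1}\cdots\Psi_{S_l}$, and $\Psi_{S_j}$ is
invariant under $X_{S_j}e_1$. By (b2),
\[
|\bE_z\Psi_G(z)|^{2^l}\le
\bE_z\,\bE_{k_j\in X_{S_j}}\,
\Delta_{k_1e_1}\cdots\Delta_{k_le_1}\Psi_I(z).
\]
The hypothesis says that $k_j|_I$ is uniformly distributed on $X|_I$.
Hence the average of the right side over $h_1,\dots,h_r$ is at most
$\beta_{r+l}(X|_I)^{2^{r+l}}$. Jensen's inequality gives the claim.

$(iii)$ On a coset of $X^2$ we have $\Omega_G=e^{if}$, where
\[
f(\zeta)=\sum_{t\in G}g(\alpha_t\zeta),\qquad
\alpha_t\zeta=\lambda_t\zeta+c_t,\qquad\zeta\in\bF^2,
\]
with $\lambda_t\in\bF\setminus\{0\}$ and $c_t\in\bF^2$. There are
finitely many such $f$, so it is enough to exclude that the box norm
equals $1$. Suppose it does, and write
$\partial_hf(\zeta)=f(\zeta+h)-f(\zeta)$. Then
$\partial_{h_1e_1}\cdots\partial_{h_re_r}f$ takes values in
$2\pi\mathbb Z$ for all $h_j\in\bF$. By the choice of $g$ it vanishes.
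A real function of the form $\partial_{he_1}f'$ has sum zero on each
line parallel to $e_1$, so it is zero if it is constant on these lines.
We can therefore remove the derivatives with $j>4$, and we get
\begin{equation}\label{eq:cube}
\sum_{t\in G}\ \sum_{\epsilon\in\{0,1\}^4}(-1)^{|\epsilon|}
g(y_{t,\epsilon})=0,\qquad
y_{t,\epsilon}=\alpha_t\Big(\zeta+\sum_{j=1}^4\epsilon_jh_je_j\Big),
\end{equation}
for all $(\zeta,h)\in\bF^6$.

Fix $t_0\in G$ and let $y=\alpha_{t_0}\zeta$. The equation
$y_{t,\epsilon}=y$ holds identically in $(\zeta,h)$ only when
$\epsilon=0$ and $\alpha_t=\alpha_{t_0}$. The equation
$y_{t,\epsilon}=\iota y$ never holds identically, because $\iota$ is
not a scalar. An affine equation which is not an identity holds on at
most a fraction $1/p$ of $\bF^6$, and we have at most
$2\cdot16\cdot32<p$ of them. Choose $(\zeta,h)$ which satisfies none.
Then $\iota y\ne y$, and the orbit of $y$ contributes a positive
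integer multiple of $g(y)$ to \eqref{eq:cube}. This contradicts linear
independence.
\end{proof}

\begin{remark}
Part $(iii)$ is where $U\otimes U$ and $U\otimes U^T$ part ways. The
transpose replaces $g$ by $-g$, and the two phases then cancel on the
line spanned by $(1,1)$. Part $(ii)$ is the Cauchy--Schwarz argument of
\cite{gt} applied to blocks of coordinates. It is also close to the use
of nested commutators in \cite{bk}.
\end{remark}

Call $J\subseteq G$ \textit{$l$-good} if $|S|\le l\,\rk(S|J)$ for all
$S\subseteq G\setminus J$. In this case each point outside $J$ has rank
one over $J$. So $G\setminus J$ is partitioned into maximal sets $C$
with $\rk(C|J)=1$, which we call \textit{$J$-classes}. Each has at most
$l$ elements. If $J\subseteq J'$ are both good, every $J'$-class is a
union of $J$-classes. We shall use two facts.
\begin{enumerate}
\item[(m1)] For any $J$, if $D\subseteq G\setminus J$ maximizes
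$|D|-l\,\rk(D|J)$, then $J\cup D$ is $l$-good and $|D|\ge l\,\rk(D|J)$.
This follows by comparing $D$ with $D\cup S$ and with $\emptyset$.
\item[(m2)] If $J$ is $l$-good, then $G\setminus J$ is a disjoint union
of $l$ sets $S_j$, possibly empty, with $\rk(S_j|J)=|S_j|$. This is
Edmonds' matroid partition theorem \cite{e}.
\end{enumerate}

\begin{proposition}\label{prop:subspace}
For all integers $1\le q\le32$ and $r\ge4$ there is $c(q,r)>0$ such
that $\beta_r(X)\le e^{-c(q,r)|G|}$ for every subspace
$X\subseteq\bF^G$ with $|G|\le q\dim X$.
\end{proposition}

\begin{proof}
We use induction on $q$, for all $r$ at once. Let $N=|G|>0$.

Apply (m1) with $J=\emptyset$ and $l=2q$. The resulting $D$ has
$\rk(D)\le|D|/2q$. Hence $\dim X_D\ge N/2q$ and
$|G\setminus D|\le q\dim X_D$. By Lemma \ref{lemma:rules}$(i)$ we may
replace $X$ by $X_D$ and $G$ by $G\setminus D$, at the cost of a factor
$2q$ in the constant. So from now on
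\begin{equation}\label{eq:sparse}
|S|\le2q\,\rk(S)\qquad\text{for all }S\subseteq G.
\end{equation}

Let $\epsilon>0$ be a small number, depending on $q$ and $r$, which is
chosen at the end. We try to construct sets
$T_1\subseteq\dots\subseteq T_q$ such that $T_j$ is $4q$-good, all
$T_j$-classes have at least $j$ elements, and
$\rk(T_j)\le(2^j-2)\epsilon N$. We start with $T_1=\emptyset$.

Suppose that $T=T_j$ has been found, with $j<q$. Call
$I\subseteq G\setminus T$ \textit{admissible} if
\[
|I|\le(q-1)\,\rk(I|T)\quad\text{and}\quad T\cup I\text{ is $8q$-good}.
\]
The empty set is admissible. Suppose first that some admissible $I$ has
$\rk(I|T)\ge\epsilon N$. By (m2), the complement of $T\cup I$ splits
into $8q$ sets $S_i$ with $\rk(S_i|T\cup I)=|S_i|$. Then also
$\rk(S_i|T)=|S_i|$, and so $\rk(I|T\cup S_i)=\rk(I|T)$. Lemma
\ref{lemma:rules}$(i)$, $(ii)$ and the induction hypothesis give
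\[
\beta_r(X)\le\beta_r(X_T)\le\beta_{r+8q}(X_T|_I)
\le e^{-c(q-1,r+8q)\epsilon N},
\]
and the proof is finished in this case.

Otherwise let $I$ be a maximal admissible set and put $J=T\cup I$, so
that $\rk(J)\le\rk(T)+\epsilon N$. Apply (m1) to $J$ with $l=4q$, and
let $T_{j+1}=J\cup D$. By \eqref{eq:sparse},
\[
4q\,\rk(D|J)\le|D|\le2q\big(\rk(D|J)+\rk(J)\big).
\]
Thus $\rk(T_{j+1})\le2\,\rk(J)$, which is the required bound on the
rank.

It remains to check the sizes of the classes. Every $J$-class has at
least $j$ elements. So a $T_{j+1}$-class $C$ with at most $j$ elements
must be a single $J$-class. We claim that $I\cup C$ is then admissible,
contrary to maximality. The first condition holds since $|C|\le q-1$
and $\rk(C|J)=1$. For the second, let $S$ be disjoint from $J\cup C$,
and put $S'=S\cap D$ and $S''=S\setminus D$. Since $C$ has rank one
over both $J$ and $J\cup D$, it has rank one over $J\cup S'$. Hence
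$\rk(S'|J\cup C)=\rk(S'|J)$, and
\[
\rk(S|J\cup C)\ge\rk(S'|J)+s,\qquad s=\rk(S''|T_{j+1}\cup C).
\]
We have $|S'|\le8q\,\rk(S'|J)$. If $S''$ is not empty, then $s\ge1$
because $C$ is a whole $T_{j+1}$-class, and so
$|S''|\le4q(s+1)\le8qs$. This proves the claim.

We may now assume that $T=T_q$ has been constructed. Let
$t=\rk(T)\le2^q\epsilon N$. There are at most $N/q$ classes, while
$n=\dim X_T\ge N/q-t$. Choose $n$ classes whose coordinates form a
basis of the dual of $X_T$. At most $t$ classes are left over, and they
contain at most $4qt$ points. Among the chosen classes at most
$N-qn\le qt$ have more than $q$ elements.

The projection of $X_T$ to the union of the chosen classes is an
isomorphism onto a direct sum of lines, one for each class. For each
left over point we expand $e^{ig}$ in characters of $\bF^2$. By
Parseval's identity the coefficients have $\ell^1$ norm at most $p$.
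Now (b3) and Lemma \ref{lemma:rules}$(i)$, $(iii)$ give
\[
\beta_r(X)\le\beta_r(X_T)\le p^{4qt}\,\kappa_r^{\,N/q-(q+1)t}.
\]
For small $\epsilon$ this is at most $\kappa_r^{N/2q}$. When $q=1$ the
induction hypothesis was not used, so the induction starts.
\end{proof}

\subsection{Compressions of $U^{\otimes N}$}

For $\cS\subseteq\bF^N$ let $Q(\cS)$ be the number of solutions of
$x_1+x_2=x_3+x_4$ in $\cS$. The next statement is obtained by combining
two known results. The Balog--Szemer\'edi--Gowers theorem
\cite[\S2.5]{tv} gives a subset $\cS'$ with $|\cS'|\ge|\cS|/K$ and
$|\cS'+\cS'|\le K|\cS'|$, where $K=(2/\epsilon)^{O(1)}$. By
\cite{ggmt}, such a set is covered by $(2K)^{O_p(1)}$ cosets of a
subspace with at most $|\cS'|$ elements.

\begin{theorem}\label{thm:pfr}
There is a constant $C_p$ with the following property. If
$\cS\subseteq\bF^N$ is not empty and $Q(\cS)\ge\epsilon|\cS|^3$, then
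there is a subspace $X$ with $|X|\le|\cS|$, one of whose cosets
contains at least $(\epsilon/2)^{C_p}|\cS|$ points of $\cS$.
\end{theorem}

\begin{lemma}\label{lemma:two}
Let $f_2,f_3,f_4\in\ell^2(\bF^N)$ have norm at most $1$, and let
$\Lambda$ be as in \eqref{eq:form}.
\begin{enumerate}
\item[$(i)$] If $f_1$ is supported on a coset of a subspace $X$ and
$|f_1|\le|X|^{-1/2}$, then $|\Lambda|\le4\beta_4(X)^{1/4}$.
\item[$(ii)$] If $|f_1|\le n^{-1/2}$ and $f_1$ is supported on a set
$\cS$ with $|\cS|\le n$ and $Q(\cS)\le\epsilon n^3$, then
$|\Lambda|\le4\epsilon^{1/10}$.
\end{enumerate}
\end{lemma}

\begin{proof}
When one of the forms is held fixed, each of the others runs once
through $\bF^N$. Hence, for any ordering $i,j,k,l$ of the four indices,
\begin{equation}\label{eq:young}
|\Lambda|\le\|f_i\|_\infty\|f_j\|_1\|f_k\|_2\|f_l\|_2.
\end{equation}
Suppose that $|f_1|\le n^{-1/2}$ and let $R>0$. For $j\ge2$, the part
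of $f_j$ where $|f_j|>Rn^{-1/2}$ has $\ell^1$ norm at most
$n^{1/2}/R$. By \eqref{eq:young}, deleting it changes $\Lambda$ by at
most $1/R$.

$(i)$ Split the sum according to the coset of $\ell_2z$ modulo $X$.
Distinct cosets of $\ell_2z$ give distinct cosets of $\ell_3z$ and of
$\ell_4z$. By homogeneity and the Cauchy--Schwarz inequality it is
enough to bound the sum over one coset of $X^2$. Truncate $f_2,f_3,f_4$
as above with $n=|X|$. The coset has $|X|^2$ points and
$f_i\circ\ell_i$ is invariant under $Xe_i$. So (b2) gives
$|\Lambda|\le3/R+R^3\beta_4(X)$, and we take $R=\beta_4(X)^{-1/4}$.

$(ii)$ Truncate $f_2$ and $f_4$ as above. Delete also the part of $f_2$
where $|f_2|<n^{-1/2}/R$. This costs at most $1/R$ by \eqref{eq:young},
since $\|f_1\|_1\le n^{1/2}$. Now $\|f_2\|_1\le Rn^{1/2}$. Put
$\varphi_1(x)=|f_1(x/2)|$ and $\varphi_2=|f_2|$. By Plancherel's
theorem and the Cauchy--Schwarz inequality,
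\[
\|\varphi_1*\varphi_2\|_2^2
\le\|\varphi_1*\varphi_1\|_2\,\|\varphi_2*\varphi_2\|_2
\le(\epsilon n)^{1/2}\cdot Rn^{1/2}.
\]
The remaining sum is at most
$\|f_4\|_\infty\|\varphi_1*\varphi_2\|_2\|f_3\|_2$. Thus
$|\Lambda|\le3/R+R^{3/2}\epsilon^{1/4}$, and we take
$R=\epsilon^{-1/10}$.
\end{proof}

\begin{proposition}\label{prop:compression}
There are $c>0$ and $N_0$ such that the following holds for
$N\ge N_0$. For each unit vector $a\in\ell^2(\bF^N)$ there is a
projection $P$ onto fewer than $p^{N/16}$ standard basis vectors with
\[
\big\|(a^*\otimes1)\,U^{\otimes N}(a\otimes1)\big\|
\le\|Pa\|^2+2e^{-cN}.
\]
\end{proposition}

\begin{proof}
Order the entries of $a$ by decreasing modulus. Let
$n_0=\lceil p^{N/16}\rceil$ and let $P$ keep the first $n_0-1$ of them.
We shall show that
\begin{equation}\label{eq:tail}
|\Lambda(a-Pa,f_2,f_3,f_4)|\le e^{-cN}
\end{equation}
whenever $f_2,f_3,f_4$ have norm at most $1$. Since $U$ is
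self-adjoint, \eqref{eq:tail} lets us replace $a$ by $Pa$ first on the
right and then on the left of $U^{\otimes N}$. This gives the
proposition.

The vector $a-Pa$ is a sum of at most $1+N\log_2p$ vectors $f$, each
made of the entries in positions $n,\dots,2n-1$ for some $n=2^jn_0$.
Such an $f$ is bounded by $n^{-1/2}$ and its support $\cS$ has at most
$n$ points. Let $\epsilon=e^{-c_1N}$ and $L=(2/\epsilon)^{C_p+1}$. With
$c_0=c(32,4)$, choose $c_1>0$ so small that
$L\le\min(p^{N/32},e^{c_0N/8})$ for large $N$.

If $Q(\cS)>\epsilon n^3$, then $|\cS|\ge\epsilon n$ and
$Q(\cS)\ge\epsilon|\cS|^3$. Theorem \ref{thm:pfr} gives a coset of a
subspace $X$, with $|X|\le n$, which contains at least $n/L$ points of
$\cS$. Remove these points and repeat. After at most $L$ steps the
remaining set has $Q\le\epsilon n^3$. Each subspace that occurs has
$|X|\ge n/L\ge p^{N/32}$, so $\beta_4(X)\le e^{-c_0N}$ by Proposition
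\ref{prop:subspace}. By Lemma \ref{lemma:two},
\[
|\Lambda(f,f_2,f_3,f_4)|\le4Le^{-c_0N/4}+4\epsilon^{1/10}
\le4e^{-c_0N/8}+4e^{-c_1N/10}.
\]
Summing over $f$ proves \eqref{eq:tail}.
\end{proof}

\subsection{A sum of free pieces}

Proposition \ref{prop:compression} says nothing about vectors which are
sparse in the standard basis. We deal with them by adding up copies of
$U$ written in different bases. To control the norm of the sum we use
the following fact. If $Z_1,\dots,Z_p$ are fixed unitary matrices and
$W_1,\dots,W_p$ are independent $M\times M$ Haar unitaries, then almost
surely
\begin{equation}\label{eq:free}
\lim_{M\to\infty}\Big\|\sum_{\theta=1}^pZ_\theta\otimes W_\theta\Big\|
=2\sqrt{p-1}.
\end{equation}
Indeed, by the strong convergence theorem of Collins and Male
\cite{cm}, the limit is $\|\sum Z_\theta\otimes u_\theta\|$ with
$u_\theta$ free Haar unitaries. The $Z_\theta\otimes u_\theta$ are
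again free Haar unitaries, and the norm of their sum is computed in
\cite{ao}.

\begin{theorem}\label{thm:H}
For each $\gamma>0$ there are finite dimensional spaces $A,B$ and a
self-adjoint matrix $H$ on $A\otimes B$ with
\[
\|H\|<1,\qquad\|H^\Gamma\|<1,\qquad\tr(H)=0,\qquad\tr(H^2)\ge1/9,
\]
such that for all $m\ge1$ and all separable states $\sigma$ on
$A^{\otimes m}\otimes B^{\otimes m}$,
\begin{equation}\label{eq:small}
|\Tr(\sigma H^{\otimes m})|\le\gamma^m.
\end{equation}
\end{theorem}

\begin{proof}
Choose $p$ with $2p^{-1/4}\le\gamma$. With $c$ and $N_0$ from
Proposition \ref{prop:compression}, choose $k\ge\max(16,N_0)$ with
$e^{-ck}\le1/p$. For $\theta\in\bF$ let $V_\theta$ be the unitary
matrix with entries $p^{-1/2}\exp(2\pi i(\theta x^2+xy)/p)$, where
$x,y\in\bF$. By the evaluation of Gauss sums, all entries of
$V_\theta^*V_{\theta'}$ have modulus $p^{-1/2}$ when
$\theta\ne\theta'$. Let $A=(\bC^p)^{\otimes k}$ and
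$B=(\bC^p)^{\otimes k}\otimes\bC^M$, and put
\[
Z_\theta=\big((V_\theta\otimes1)U(V_\theta^*\otimes1)\big)^{\otimes k},
\qquad
H=\frac1{4\sqrt p}\sum_{\theta\in\bF}
Z_\theta\otimes(W_\theta+W_\theta^*).
\]
The $Z_\theta$ and their partial transposes are self-adjoint unitaries,
and the $W_\theta^T$ are independent Haar unitaries. So \eqref{eq:free}
gives $\|H\|<1$ and $\|H^\Gamma\|<1$ for large $M$. By asymptotic
freeness $\tr(H^2)\to1/8$. Fix a realization with these norm bounds and
with $\tr(H^2)\ge1/9$. Replacing each $W_\theta$ by
$W_\theta\oplus(-W_\theta)$ preserves these properties and makes
$\tr(H)=0$.

It is enough to prove \eqref{eq:small} for the state given by a unit
product vector $a\otimes b$. Expand $H^{\otimes m}$ as a sum over
$\vec\theta\in\bF^m$. To $\vec\theta$ corresponds the basis of
$A^{\otimes m}$ formed by the columns of
$\bigotimes_tV_{\theta_t}^{\otimes k}$. Proposition
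\ref{prop:compression}, applied in this basis with $N=km$, gives a
projection $P_{\vec\theta}$. Since $\|W_\theta+W_\theta^*\|\le2$, we
obtain
\begin{equation}\label{eq:expand}
|\langle a\otimes b,H^{\otimes m}(a\otimes b)\rangle|
\le(2\sqrt p)^{-m}\Big(\Big\|\sum_{\vec\theta}P_{\vec\theta}\Big\|
+2p^me^{-ckm}\Big).
\end{equation}

The norm of $\sum P_{\vec\theta}$ equals that of the block matrix
$(P_{\vec\theta}P_{\vec\theta'})$, so it is at most
$\max_{\vec\theta}\sum_{\vec\theta'}\|P_{\vec\theta}P_{\vec\theta'}\|$.
If $\vec\theta$ and $\vec\theta'$ differ in at least $m/4$ places, the
inner products between vectors of the two bases have modulus at most
$p^{-km/8}$. Estimating by the Hilbert--Schmidt norm,
\[
\|P_{\vec\theta}P_{\vec\theta'}\|\le p^{km/16}p^{-km/8}\le p^{-m}.
\]
For given $\vec\theta$, the number of other $\vec\theta'$ is at most
$2^mp^{m/4}$. Hence the right side of \eqref{eq:expand} is at most
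\[
(2\sqrt p)^{-m}\big(2^mp^{m/4}+3\big)\le(2p^{-1/4})^m\le\gamma^m.
\qedhere
\]
\end{proof}

\begin{remark}\label{rem:phi}
Let $\phi$ be the standard maximally entangled vector on two copies of
$A\otimes B$. It is the tensor product of a vector in $A\otimes A$ and
a vector in $B\otimes B$, and so it is a product vector in our sense.
In contrast with \eqref{eq:small} we have
$\langle\phi,(H\otimes H^T)\phi\rangle=\tr(H^2)\ge1/9$.
\end{remark}

\section{Failure of additivity for a state and its transpose}

\subsection{Framework and previous results on $E_R$}

The function $E_R$ is convex, subadditive, invariant under the
transpose, and does not increase when a subsystem is discarded. Hence
\begin{equation}\label{eq:range}
\ER(\rho^T)=\ER(\rho)\le\ER(\rho\otimes\rho^T)\le2\ER(\rho).
\end{equation}
We shall also use the following standard properties.
\begin{enumerate}
\item[(e1)] If $\rho\le e^R\sigma$, then $D(\rho\|\sigma)\le R$.
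\item[(e2)] If $Y$ is positive definite, then
$D(\rho\|\sigma)\ge\Tr(\rho\log Y)-\log\Tr(\sigma Y)$. This follows by
measuring in an eigenbasis of $Y$ and applying Jensen's inequality.
\item[(e3)] If $\rho_n$ are states with
$\|\rho_n-\rho^{\otimes n}\|_1\to0$, then
$E_R(\rho_n)=E_R(\rho^{\otimes n})+o(n)$, see \cite{dh}.
\end{enumerate}
Let $F(\rho,\tau)=\|\sqrt\rho\sqrt\tau\|_1$ be the fidelity. It is
monotone in each argument for the operator order.

The next lemma plays the role of the blurring arguments in \cite{bp,l}.
Its proof uses the Chebyshev approximation of the AND function
\cite{ns}. The idea of repairing a vector with a low degree polynomial
is taken from the recent work on strong converses \cite{ct}.

\begin{lemma}\label{lemma:repair}
Let $\varrho$ be a bipartite state on $\cK$. Suppose that for all large
$n$ there are a state $\tau_n$ and a separable state $\sigma_n$ on
$\cK^{\otimes n}$ with
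\[
\tau_n\le e^{nR+o(n)}\sigma_n,\qquad
F(\varrho^{\otimes n},\tau_n)\ge n^{-O(1)}.
\]
Then $\ER(\varrho)\le R$.
\end{lemma}

\begin{proof}
Let $\psi\in\cK\otimes\cK'$ purify $\varrho$, where
$\dim\cK'=\dim\cK=K$. By Uhlmann's theorem $\tau_n$ has a purification
$\chi\in(\cK\otimes\cK')^{\otimes n}$ with
$\mu=\langle\psi^{\otimes n},\chi\rangle\ge n^{-O(1)}$. Let $Y_t$ be
the reflection $2\psi\psi^*-1$ on the $t^{\mathit{th}}$ copy. The
operator $\mathcal N=\sum_t(1-Y_t)/2$ has spectrum in $\{0,\dots,n\}$,
and its kernel is spanned by $\psi^{\otimes n}$.

Let $L=\lceil n^{2/3}\rceil$, let $T_L$ be the Chebyshev polynomial of
degree $L$, and put
\[
f(x)=T_L\Big(\frac{n+1-2x}{n-1}\Big)\Big/T_L\Big(\frac{n+1}{n-1}\Big).
\]
Then $f(0)=1$ and $|f|\le\min\big(1,2(1+2/\sqrt n)^{-L}\big)$ on
$[1,n]$. This decays faster than any power of $n$. Therefore
$\chi'=\mu^{-1}f(\mathcal N)\chi$ satisfies
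$\|\chi'-\psi^{\otimes n}\|\to0$.

With $Y_S=\prod_{t\in S}Y_t$ we can write
$f(\mathcal N)=\sum_{|S|\le L}c_SY_S$, and $\sum|c_S|^2\le1$ by
Parseval's identity on $\{-1,1\}^n$. The Cauchy--Schwarz inequality
gives
\[
\chi'\chi'^*\le\mu^{-2}\sum_{|S|\le L}Y_S\chi\chi^*Y_S.
\]
Take the partial trace over the copies of $\cK'$. The term indexed by
$S$ becomes a state $\omega$ whose marginal outside $S$ is that of
$\tau_n$. Averaging over the Weyl operators on $S$ shows that
$\omega\le K^{|S|}1_S\otimes\omega_{S^c}$, and so
\[
\omega\le K^{|S|}e^{nR+o(n)}\,1_S\otimes(\sigma_n)_{S^c}.
\]
The operator $1_S\otimes(\sigma_n)_{S^c}$ is separable and has trace
$K^{|S|}$. There are at most $(n+1)^L=e^{o(n)}$ sets $S$. So the
marginal $\varrho_n$ of $\chi'/\|\chi'\|$ on $\cK^{\otimes n}$ is at
most $e^{nR+o(n)}$ times a separable state. Since
$\|\varrho_n-\varrho^{\otimes n}\|_1\to0$, we conclude by (e1) and
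(e3).
\end{proof}

\subsection{On Schur--Weyl duality}

Let $d=\dim(A\otimes B)$. Recall that
\[
(\bC^d)^{\otimes n}=\bigoplus_\lambda
\mathcal Q_\lambda\otimes\mathcal P_\lambda,
\]
where the $\mathcal P_\lambda$ are pairwise inequivalent irreducible
representations of the symmetric group $S_n$, and
$\sum_\lambda\dim\mathcal Q_\lambda\le n^{O(1)}$ for fixed $d$. We
write $m_\lambda=\dim\mathcal P_\lambda$. For a state $\rho$ we have
$\rho^{\otimes n}=\bigoplus_\lambda\rho_\lambda\otimes1$ with
$\rho_\lambda\ge0$.

\begin{proposition}\label{prop:upper}
Every state $\rho$ on $A\otimes B$ satisfies
\[
\ER(\rho\otimes\rho^T)\le\log d-S(\rho).
\]
\end{proposition}

\begin{proof}
For large $n$, the eigenvalues of $\rho^{\otimes n}$ not exceeding
$\exp(-nS(\rho)+n^{2/3})$ have sum at least $1/2$, by Chebyshev's
inequality. So there are $\lambda$ and a unit eigenvector $\xi$ of
$\rho_\lambda$ whose eigenvalue $\nu$ obeys this bound and satisfies
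$\nu m_\lambda\ge n^{-O(1)}$. In particular
$m_\lambda\ge e^{nS(\rho)-o(n)}$.

On the space of $(\rho^T)^{\otimes n}=\bar\rho^{\,\otimes n}$ we use
the complex conjugate decomposition. Take the product vector
$\phi^{\otimes n}$ of Remark \ref{rem:phi}, and apply a uniformly
random permutation to the first $n$ copies of $A\otimes B$. A
permutation is a product of unitaries on the $A$ factors and on the $B$
factors, so the resulting state $\sigma_n$ is separable. By Schur's
lemma,
\[
\sigma_n=\bigoplus_{\lambda'}
\frac{m_{\lambda'}\dim\mathcal Q_{\lambda'}}{d^n}\,\tau_{\lambda'},
\qquad
\tau_{\lambda'}=\phi_{\lambda'}\phi_{\lambda'}^*\otimes
\frac{1}{m_{\lambda'}^2},
\]
where $\phi_{\lambda'}$ is the maximally entangled vector of
$\mathcal Q_{\lambda'}\otimes\overline{\mathcal Q}_{\lambda'}$ and the
second factor is the maximally mixed state of
$\mathcal P_{\lambda'}\otimes\overline{\mathcal P}_{\lambda'}$. Thus
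\[
\tau_\lambda\le\frac{d^n}{m_\lambda}\,\sigma_n
\le e^{n(\log d-S(\rho))+o(n)}\sigma_n.
\]
On the other hand, with $\zeta=\xi\otimes\bar\xi$ we have
$(\rho\otimes\rho^T)^{\otimes n}\ge\nu^2\,\zeta\zeta^*\otimes1$. Hence
\[
F\big((\rho\otimes\rho^T)^{\otimes n},\tau_\lambda\big)
\ge\nu m_\lambda|\langle\zeta,\phi_\lambda\rangle|
=\frac{\nu m_\lambda}{\sqrt{\dim\mathcal Q_\lambda}}\ge n^{-O(1)},
\]
and Lemma \ref{lemma:repair} applies.
\end{proof}

\subsection{Main results}

By \eqref{eq:range}, the following theorem gives the largest violation
of \eqref{eq:add} that is possible.

\begin{theorem}\label{thm:main}
For all $R,\eta>0$ there is a finite dimensional bipartite state
$\rho$, with $\rho^\Gamma\ge0$, such that
\[
\ER(\rho)=\ER(\rho^T)\ge R
\qquad\text{and}\qquad
\ER(\rho\otimes\rho^T)\le\ER(\rho)+\eta.
\]
In particular the regularized relative entropy of entanglement is not
additive.
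\end{theorem}

\begin{proof}
Let $j=\lceil36(R+\eta)\rceil$ and take $H$ from Theorem \ref{thm:H}
with $\gamma=\eta/j$. Then $\rho_0=(1+H)/d$ is a state and
$\rho_0^\Gamma\ge0$. Since $(1+x)\log(1+x)\ge x+x^2/4$ on $[-1,1]$, we
have
\[
\delta:=\log d-S(\rho_0)=\tr\big((1+H)\log(1+H)\big)\ge1/36.
\]
Let $\sigma$ be a separable state on $n$ copies. Its marginals are
separable, so expanding the product and using \eqref{eq:small} gives
\begin{equation}\label{eq:witness}
\Tr\big(\sigma(1+H)^{\otimes n}\big)
\le\sum_{m=0}^n\binom nm\gamma^m\le e^{\gamma n}.
\end{equation}
By (e2) with $Y=(1+H)^{\otimes n}$ we get
$D(\rho_0^{\otimes n}\|\sigma)\ge n(\delta-\gamma)$. Thus
$\rho=\rho_0^{\otimes j}$ satisfies $\ER(\rho)\ge j\delta-\eta\ge R$.
By Proposition \ref{prop:upper},
$\ER(\rho\otimes\rho^T)\le j\delta\le\ER(\rho)+\eta$.
\end{proof}

Two consequences follow quickly. It was shown in \cite{bhpv} that
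\eqref{eq:add} is equivalent to the monotonicity of $\ER$ on average
under local operations and classical communication. In our example a
local measurement increases $\ER$ whatever its outcome is.

\begin{corollary}
Let $\rho$ be as in Theorem \ref{thm:main}, and let
\[
\omega=\tfrac12\,e_{11}\otimes\rho+\tfrac12\,e_{22}\otimes\rho^T,
\]
where the matrix units act on an extra qubit on the side of $A$. Then
$\ER(\omega)\le(\ER(\rho)+\eta)/2$. Measuring the qubit leaves $\rho$
or $\rho^T$, so it almost doubles $\ER$.
\end{corollary}

\begin{proof}
By convexity, $E_R(\omega^{\otimes n})$ is at most the mean of
$E_R(\rho^{\otimes i}\otimes(\rho^T)^{\otimes(n-i)})$, where $i$ is
binomial with parameters $n$ and $1/2$. Group the factors into
$\min(i,n-i)$ pairs. On average $O(\sqrt n)$ factors are left over. By
subadditivity the mean is at most
$\frac n2\ER(\rho\otimes\rho^T)+o(n)$.
\end{proof}

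Next, for a unit vector $\psi$ in a product of three Hilbert spaces,
the geometric measure is
$E_G(\psi)=-\log\max|\langle\psi,a\otimes b\otimes c\rangle|^2$, where
$a,b,c$ are unit vectors. It is known not to be additive, see
\cite{zch}. We find that regularization does not restore additivity.

\begin{corollary}
Let $E_G^\infty(\psi)=\lim_n\frac1nE_G(\psi^{\otimes n})$. There is a
tripartite unit vector $\psi$ with
$E_G^\infty(\psi\otimes\bar\psi)<E_G^\infty(\psi)+E_G^\infty(\bar\psi)$.
\end{corollary}

\begin{proof}
Take $H$ from Theorem \ref{thm:H} with $\gamma=1/20$, and let $\psi$
purify $\rho_0=(1+H)/d$. Maximizing first over the third vector shows
that $e^{-E_G(\psi^{\otimes n})}$ is the largest expectation of
$\rho_0^{\otimes n}$ in a unit product vector. By \eqref{eq:witness},
$E_G^\infty(\psi)=E_G^\infty(\bar\psi)\ge\log d-1/20$. By Remark
\ref{rem:phi} and subadditivity,
$E_G^\infty(\psi\otimes\bar\psi)\le2\log d-\log(10/9)$. Finally,
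$\log(10/9)>1/10$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ao} C. A. Akemann and P. A. Ostrand, Computing norms in group
$C^*$-algebras, \textit{Amer. J. Math.} \textbf{98} (1976).

\bibitem{bo} J. Bourgain, More on the sum-product phenomenon in prime
fields and its applications, \textit{Int. J. Number Theory} \textbf{1}
(2005).

\bibitem{bhpv} F. G. S. L. Brand\~ao, M. Horodecki, M. B. Plenio and
S. Virmani, Remarks on the equivalence of full additivity and
monotonicity for the entanglement cost, \textit{Open Syst. Inf. Dyn.}
\textbf{14} (2007).

\bibitem{bp} F. G. S. L. Brand\~ao and M. B. Plenio, A generalization
of quantum Stein's lemma, and A reversible theory of entanglement and
its relation to the second law, \textit{Comm. Math. Phys.} \textbf{295}
(2010).

\bibitem{bk} S. Bravyi and R. K\"onig, Classification of topologically
protected gates for local stabilizer codes, \textit{Phys. Rev. Lett.}
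\textbf{110} (2013).

\bibitem{ct} H.-C. Cheng and M. Tomamichel, No information transmission
through quantum channels above capacity, arXiv:2609.08998.

\bibitem{csw} M. Christandl, N. Schuch and A. Winter, Entanglement of
the antisymmetric state, \textit{Comm. Math. Phys.} \textbf{311}
(2012).

\bibitem{cm} B. Collins and C. Male, The strong asymptotic freeness of
Haar and deterministic matrices, \textit{Ann. Sci. \'Ec. Norm.
Sup\'er.} \textbf{47} (2014).

\bibitem{cy} B. Collins and S.-G. Youn, Additivity violation of the
regularized minimum output entropy, arXiv:1907.07856.

\bibitem{dh} M. J. Donald and M. Horodecki, Continuity of relative
entropy of entanglement, \textit{Phys. Lett. A} \textbf{264} (1999).

\bibitem{e} J. Edmonds, Minimum partition of a matroid into independent
subsets, \textit{J. Res. Nat. Bur. Standards} \textbf{69B} (1965).

\bibitem{fn} M. Fukuda and I. Nechita, Additivity rates and PPT
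property for random quantum channels, arXiv:1411.6881.

\bibitem{ggmt} W. T. Gowers, B. Green, F. Manners and T. Tao, Marton's
conjecture in abelian groups with bounded torsion, arXiv:2404.02244.

\bibitem{gt} B. Green and T. Tao, Linear equations in primes,
\textit{Ann. of Math.} \textbf{171} (2010).

\bibitem{hy} M. Hayashi and H. Yamasaki, Generalized quantum Stein's
lemma and second law of quantum resource theories, arXiv:2408.02722.

\bibitem{hw} P. Hayden and A. Winter, Counterexamples to the maximal
$p$-norm multiplicativity conjecture for all $p>1$, \textit{Comm. Math.
Phys.} \textbf{284} (2008).

\bibitem{l} L. Lami, A solution of the generalised quantum Stein's
lemma, arXiv:2408.06410.

\bibitem{mps} J. A. Mingo, M. Popa and K. Szpojankowski, On the partial
transpose of a Haar unitary matrix, arXiv preprint, May 2021.

\bibitem{mo} A. Montanaro, Weak multiplicativity for random quantum
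channels, \textit{Comm. Math. Phys.} \textbf{319} (2013).

\bibitem{ns} N. Nisan and M. Szegedy, On the degree of Boolean
functions as real polynomials, \textit{Comput. Complexity} \textbf{4}
(1994).

\bibitem{tv} T. Tao and V. Vu, \textit{Additive Combinatorics},
Cambridge University Press, 2006.

\bibitem{vprk} V. Vedral, M. B. Plenio, M. A. Rippin and P. L. Knight,
Quantifying entanglement, \textit{Phys. Rev. Lett.} \textbf{78} (1997).

\bibitem{vw} K. G. H. Vollbrecht and R. F. Werner, Entanglement
measures under symmetry, \textit{Phys. Rev. A} \textbf{64} (2001).

\bibitem{w} J. Wang, Unbounded Holevo additivity gaps in finite
dimensions, arXiv:2609.18222.

\bibitem{zch} H. Zhu, L. Chen and M. Hayashi, Additivity and
non-additivity of multipartite entanglement measures, \textit{New J.
Phys.} \textbf{12} (2010).

\end{thebibliography}

\end{document}
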